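\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,latexsym}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\N}{{\mathbb{N}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\Fh}{{\mathcal F}}
\newcommand{\Gh}{{\mathcal G}}
\newcommand{\Ih}{{\mathcal I}}
\newcommand{\Kh}{{\mathcal K}}
\newcommand{\Nh}{{\mathcal N}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\rk}{\mathrm{rk}\,}
\newcommand{\diag}{\mathrm{diag}\,}
\newcommand{\ddet}{\mathrm{det}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\halb}{\frac{1}{2}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newenvironment{proof}{\noindent {\bf Proof}}{\mbox{}\hspace*{\fill}$\Box$\medskip}
\begin{document}
\title{Fuglede--Kadison determinants and Rokhlin entropy for actions of countable groups}
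\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec:1}

Let $\Gamma$ be a countably infinite group and let $f$ be an $n \times n$ matrix over $\Z\Gamma$. The Pontrjagin dual $X_f$ of the module $(\Z\Gamma)^n / (\Z\Gamma)^n f$ is a compact abelian group, and $\Gamma$ acts on it preserving the Haar measure. Deninger \cite{D} proved that the entropy of this action is $\log \det_{\Nh\Gamma} f$ if $n = 1$, the group is finitely generated and has a strong F{\o}lner sequence, and $f$ is positive and invertible in $L^1(\Gamma)$. After work of Deninger--Schmidt \cite{DS} and Li \cite{Li}, the formula was established by Li and Thom \cite{LT} for all amenable groups and all $f$ which are injective on $L^2(\Gamma)^n$. Hayes \cite{H1} extended it to the sofic entropy of all sofic groups, following \cite{B1}, \cite{KL} and \cite{BL}.

Sofic entropy counts finite models of an action. Seward's Rokhlin entropy \cite{S1} measures the size of generating partitions. It is defined for every countable group and is an upper bound for sofic entropy. Whether the two agree is a basic open problem, and Bowen points out in \cite{B2} \S\,10 that it is open even for the actions $X_f$. Agreement is known for Bernoulli shifts over sofic groups, hence for the $X_f$ shown to be Bernoulli in \cite{LS} and \cite{LL}, and for certain Gibbs measures \cite{Al}, \cite{AP}. In this paper we prove the determinant formula for Rokhlin entropy.

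We write $h(X)$ for the Rokhlin entropy of a free action $X$. For a non-free action we take the entropy relative to an independent Bernoulli shift, see section \ref{sec:2}. For amenable groups $h$ is the classical entropy. Set $h_f = h(X_f)$. By $B_t$ we denote a Bernoulli shift whose base is finite with Shannon entropy $t$; thus $B_0$ is a point. As in \cite{S2}, the group $\Gamma$ has property RBS if the Rokhlin entropy of every Bernoulli shift over $\Gamma$ is the entropy of its base. All sofic groups have this property.

Let $\mu_f$ be the spectral measure of $|f|$, of total mass $n$, so that $\log\det_{\Nh\Gamma} f = \int \log\lambda \, d\mu_f$. Define
\[
c(f) = 0 \quad \mbox{if} \; \int \lambda^{-2} d\mu_f \le n \; , \qquad
c(f) = \int_{[0,1)} \log \frac{1}{\lambda} \, d\mu_f \quad \mbox{otherwise.}
\]
This number is finite if $\det_{\Nh\Gamma} f > 0$. For $n = 1$ the first case means that $f$ has an inverse in $L^2(\Gamma)$ with $\|f^{-1}\|_2 \le 1$.

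\begin{theorem}
\label{t1}
Let $\Gamma$ have property RBS and let $f \in M_n(\Z\Gamma)$ be injective on $L^2(\Gamma)^n$. Then $\det_{\Nh\Gamma} f \ge 1$ and the following hold:\\
a) $h(X_f \times B_t) = \log\det_{\Nh\Gamma} f + t$ for every $t \ge c(f)$.\\
b) In particular $h_f = \log\det_{\Nh\Gamma} f$ if $\int \lambda^{-2} d\mu_f \le n$.\\
c) $k \log\det_{\Nh\Gamma} f \le h(X_f^k) \le k \log\det_{\Nh\Gamma} f + c(f)$ for every $k \ge 1$.
\end{theorem}

For amenable groups entropy is additive, so that a) contains the formulas of Deninger and of Li--Thom for $h_f$. For sofic groups, a) and b) together with \cite{H1} show that Rokhlin entropy equals sofic entropy for the actions in question. Part b) applies to every $f = N + g$ in $\Z\Gamma$ with $\|g\|_1 < |N|$ and to all products of such elements, since these satisfy $\|f^{-1}\|_1 \le 1$. It also applies to all large multiples of any $f$ with an inverse in $L^2(\Gamma)$.

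The class of groups in the theorem cannot be enlarged, because b) for the integers $f = N$ already implies RBS, by \cite{S2}. The upper bound, which is the main part of the theorem, needs no assumption on the group:

\begin{theorem}
\label{t2}
Let $\Gamma$ be any countably infinite group and let $\det_{\Nh\Gamma} f > 0$. For every ergodic action $Z$ we have
\[
h(X_f \times Z) \le \log\ddet_{\Nh\Gamma} f + \max \{ h(Z) , c(f) \} \; .
\]
\end{theorem}

The inequality $\det_{\Nh\Gamma} f \ge 1$ is an input in \cite{LT} and \cite{H1}. Here it is deduced from entropy theory, for all matrices:

\begin{theorem}
\label{t3}
A group with property RBS satisfies L\"uck's determinant conjecture: for every rectangular matrix $f$ over $\Z\Gamma$ we have $\int_{(0,\infty)} \log\lambda \, d\mu_f \ge 0$.
\end{theorem}

A counterexample to the conjecture for general groups is given in \cite{O}. We do not know a non-sofic group with property RBS.

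One case remains open. If $\Gamma$ is not amenable and $c(f) > 0$, then for $X_f$ itself we only obtain $\log\det_{\Nh\Gamma} f \le h_f \le \log\det_{\Nh\Gamma} f + c(f)$. We discuss this in section \ref{sec:7}.

The proofs use no finite models. They rest on an estimate of the Rokhlin entropy of an integer valued process by the determinant of its covariance. This estimate combines the random past of Kieffer, applied to Rokhlin entropy in \cite{S3}, with a Szeg\H{o} formula for random orders of the kind proved by Austin \cite{Au}. To apply it we lift points of $X_f$ to real processes by adding large random integers. The entropy of these integers is then recovered by the ``bits-back'' method of data compression \cite{FH}, interleaved over many small layers as in \cite{KAH}. The layers come from a Gaussian elimination whose pivots are chosen by a maximal volume argument, in the spirit of restricted invertibility \cite{BT}. Convolutions of independent processes with an inverse of $f$ were used before in \cite{B1} and \cite{H2}.

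\section{Background on entropy}
\label{sec:2}

All actions are measure preserving actions of $\Gamma$ on standard probability spaces, and null sets are ignored. A {\it process} on an action $Y$ is an equivariant measurable map from $Y$ to a shift space. A countable partition is regarded as a process, and a list of processes stands for the invariant $\sigma$-algebra which it generates. We say that $\Fh$ {\it determines} $\Gh$ if $\Gh \subset \Fh$. With $\Ih$ the $\sigma$-algebra of invariant sets, put
\[
h_Y(\Gh \mid \Fh) = \inf \{ H(\alpha \mid \Fh , \Ih) : \mbox{the countable partition $\alpha$, $\Fh$ and $\Ih$ determine $\Gh$} \} \; .
\]
This does not increase if $Y$ is replaced by an extension. We omit $Y$ when it is clear. The Rokhlin entropy of $Y$ is the case where $\Gh$ is the full $\sigma$-algebra, also denoted $Y$, and $\Fh$ is trivial. We use the following results.

\begin{itemize}
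\item[(R1)] $h(\Gh , \Gh' \mid \Fh) \le h(\Gh \mid \Fh) + h(\Gh' \mid \Gh , \Fh)$, \cite{AS} Corollary 1.5.
\item[(R2)] If $Y$ is ergodic and non-atomic and $h(\Gh \mid \Fh) < H({\bf p})$ for a probability vector ${\bf p}$, then there is a partition with distribution ${\bf p}$ which together with $\Fh$ determines $\Gh$, \cite{S1}, \cite{S2} \S\,2.
\item[(R3)] If the orbits are infinite, then $h(Y \mid \Fh)$ is the infimum of $H(\alpha)$ over all $\alpha$ which together with $\Fh$ determine $Y$, \cite{AS} Corollary 1.4.
\item[(R4)] If $X$ is free and $B$ is any Bernoulli shift, then $h_{X \times B}(X \mid B)$ is the Rokhlin entropy of $X$, \cite{S3} Corollary 1.3.
\end{itemize}

Set $V = \Gamma \times \{1, \ldots, n\}$ and let $\Omega = ([0,1]^{\N})^V$ carry the product of Lebesgue measures. For any action $X$ we define
\[
h(X) = h_{X \times \Omega}(X \mid \Omega) \; .
\]
By (R4) this is the Rokhlin entropy if $X$ is free. For amenable $\Gamma$ it is the Kolmogorov--Sinai entropy, \cite{AS} Corollary 7.1. The product of $\Omega$ with any Bernoulli shift is isomorphic to $\Omega$. So we may add further independent i.i.d.\ processes to $\Omega$ without changing $h(X)$.

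A point of $\Omega$ is a sequence of independent fields in $[0,1]^V$. A {\it random} set, map or operator is an equivariant measurable function of finitely many of these fields. A field which has not been used so far is {\it fresh}. The density of a random set $S \subset V$ is $|S| = \sum_i \mathrm{Prob}((e,i) \in S)$, so that $|V| = n$. With a fresh field we can subdivide $S$ into parts of prescribed densities. We can also form a {\it $p$-percolation} of $S$, keeping each site independently with probability $p$. In a free ergodic action, any two equivariant subsets of $V$ of the same density are related by an equivariant measurable bijection, cf.\ \cite{KM} \S\,7.

Write $[x] = \lfloor x + \halb \rfloor$. A sequence of real processes $\nu$ on $V$ is {\it negligible} if $\E \nu_v^2 \to 0$ for every $v$.

\begin{lemma}
\label{t4}
a) If $\Delta$ is negligible and integer valued, then $h(\Delta \mid \Fh) \to 0$ for any choice of the $\sigma$-algebras $\Fh$.\\
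b) If $\nu$ is negligible and every $\tau_v$ is uniformly distributed on $[-\halb , \halb]$, then $[\tau + \nu]$ is negligible.
\end{lemma}

\begin{proof}
The Shannon entropy of an integer valued random variable tends to zero with its second moment. This gives a). For b), fix $0 < \beta < \halb$. If $|\nu_v| \le \beta$, then $|[\tau_v + \nu_v]| \le 1$, with equality only if $|\tau_v| \ge \halb - \beta$. Otherwise $|[\tau_v + \nu_v]| \le (1 + \beta^{-1}) |\nu_v|$. Hence $\E [\tau_v + \nu_v]^2 \le 2\beta + (1 + \beta^{-1})^2 \E \nu_v^2$.
\end{proof}

The next lemma stores part of a partition on a prescribed sparse set. Let $H_2(p)$ be the entropy of the vector $(p , 1-p)$.

\begin{lemma}
\label{t5}
Let $Y$ be an ergodic extension of $\Omega$ and $q$ a partition of $Y$ with $H(q) < \infty$. Let $T$ be a random set of density $0 < p < 1$ and let $M \ge 2$. There are a $\Z/M$-valued process $q^*$ on $T$ and a partition $\beta$ of $Y$ such that $q^* , \beta , \Omega$ determine $q$ and
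\[
H(\beta) \le (H(q) - p \log M)^+ + H_2(p) \; .
\]
\end{lemma}

\begin{proof}
Let ${\bf p}_1$ be the distribution on $\{*\} \cup \Z/M$ with mass $p/M$ at each residue. Let ${\bf p}_2$ have entropy $(H(q) - p\log M)^+$. Then $H({\bf p}_1 \times {\bf p}_2) > H(q)$. By (R2), $q$ is determined by a partition $(\alpha_1 , \alpha_2)$ with this distribution. The set $T' \subset \Gamma \times \{1\}$ of sites where $\alpha_1 \neq *$ has density $p$. The factor generated by $T'$ and $\Omega$ is free and ergodic, so it contains an equivariant bijection $T' \to T$. Transport $\alpha_1$ along this bijection to get $q^*$, and set $\beta = (1_{T'} , \alpha_2)$.
\end{proof}

\section{Random operators and the Fuglede--Kadison determinant}
\label{sec:3}

Random operators on $\ell^2(V)$ are assumed to be real and essentially bounded. Those which depend on a fixed non-empty finite set of fields span the $n \times n$ matrices over a group measure space factor of type $\mathrm{II}_1$. The trace is $\Tr T = \sum_i \E\, T((e,i),(e,i))$. Two random projections of equal trace are equivalent by a random partial isometry. The usual maximality argument applies here because polar decompositions of real operators are real. The rank $\rk T$ is the trace of the range projection of $T$.

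If $|R| = |S|$, a random operator $T : \ell^2(S) \to \ell^2(R)$ has decreasing singular numbers $\mu_t(T)$, and we set $\log\det T = \int_0^{|S|} \log\mu_t(T)\,dt$. We use the standard properties of these notions, see \cite{FK}, \cite{FaK} and \cite{L} Chapter 3. The determinant is multiplicative on invertible operators and monotone on positive ones. It equals $1$ on block unipotent operators. We have $\det(1 + TT^*) = \det(1 + T^*T)$, and likewise with minus signs if $\|T\| < 1$. Compression does not increase singular numbers. Finally $\mu_t(T') \le \mu_{t-\delta}(T)$ for $t > \delta$ if $\rk(T' - T) \le \delta$. Thus if also $\|T'\| \le K$ with $K \ge 1$, then
\begin{equation}
\label{eq:1}
\log\det T' \le \delta \log K + \int_0^{(|S| - \delta)^+} \log\mu_t(T)\,dt \; .
\end{equation}
We write $X_{TT}$ for the compression of $X$ to $\ell^2(T)$ and $\diag X$ for its diagonal part.

\begin{lemma}
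\label{t6}
Let $X$ be a random operator on $\ell^2(J)$ with $K^{-1} \le X \le K$, and let $T$ be a $p$-percolation of $J$. Then
\[
| \log\det X_{TT} - p \,\Tr \log \diag X | \le |J| K^2 p^{3/2} \; .
\]
\end{lemma}

\begin{proof}
Let $X_1 = X_{TT}$, $X_0 = \diag X_1$ and $X_s = (1-s)X_0 + sX_1$. Then $\log\det X_0 = p\,\Tr\log\diag X$. An off-diagonal entry of $X$ survives with probability $p^2$, so $\|X_1 - X_0\|_2^2 \le p^2 K^2 |J|$. Also $\|X_s^{-1}\|_2^2 \le p K^2 |J|$. Since $\frac{d}{ds} \log\det X_s = \Tr X_s^{-1}(X_1 - X_0)$, the Cauchy--Schwarz inequality gives the result.
\end{proof}

Let $\xi$ be a real process on a random set $S$, defined on an extension of $\Omega$. For a positive random operator $C$ on $\ell^2(S)$ we write $\xi \preceq C$ if
\[
\E ( \langle \xi , a \rangle^2 \mid \Omega ) \le \langle Ca , a \rangle \quad \mbox{for all finitely supported} \; a \; .
\]
In this case $\langle \xi , a \rangle$ extends by continuity to all $a$ in $\ell^2(S)$. Hence $T\xi$ is defined for every random operator $T$. It is determined by $\xi$ and $\Omega$, and we have $T\xi \preceq TCT^*$ and $T'(T\xi) = (T'T)\xi$.

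\begin{theorem}
\label{t7}
Let $\xi \preceq C$, and let $\Fh$ determine $\Omega$ and $\xi \bmod \Z$. Then
\[
h(\xi \mid \Fh) \le \halb \log\det \big( 2\pi\eu \, (C + {\textstyle\frac{1}{12}}) \big) \; .
\]
\end{theorem}

\begin{proof}
Set $X = C + \frac{1}{12}$ and choose $K$ with $K^{-1} \le X \le K$. Divide $S$ into layers $T_1 , \ldots , T_l$ by letting $T_j$ be a $p_j$-percolation of $J_j = S \setminus T_{<j}$, where $p_j = 1/(l-j+1)$. Let $X^j$ be the Schur complement of $X_{T_{<j}T_{<j}}$ in $X$. It acts on $\ell^2(J_j)$, lies between $K^{-1}$ and $K$, and does not depend on the field used for $T_j$. We have $\log\det X = \sum_j \log\det X^j_{T_jT_j}$ and $|J_j| = |S|/(lp_j)$. Lemma \ref{t6} gives
\begin{equation}
\label{eq:2}
\sum_j p_j \Tr \log\diag X^j \le \log\det X + 2|S|K^2 l^{-1/2} \; .
\end{equation}
For $v$ in $T_j$ there is a vector $a \in \delta_v + \ell^2(T_{<j})$, depending on $\Omega$ only, with $X^j(v,v) = \langle Xa , a \rangle$. Since $\|a\| \ge 1$ we get
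\[
\E ( \langle \xi , a \rangle^2 \mid \Omega ) + {\textstyle\frac{1}{12}} \le X^j(v,v) \; .
\]
Given $\Fh$ and $\xi|_{T_{<j}}$, the variable $\langle \xi , a \rangle$ lies in a known coset of $\Z$ and differs from $\xi_v$ by a known amount. Adding an independent uniform variable on $[-\halb,\halb]$ turns its conditional Shannon entropy into a conditional differential entropy. For a given second moment the latter is largest for a Gaussian, \cite{CT}. So, for a fixed point of $\Omega$, the entropy of $\lfloor \xi_v \rfloor$ given $\Fh$ and $\xi|_{T_{<j}}$ is at most $\halb\log(2\pi\eu \, X^j(v,v))$. Average over $\Omega$ and sum over the sites $v = (e,i)$ lying in $T_j$. This gives
\[
h(\xi|_{T_j} \mid \xi|_{T_{<j}} , \Fh) \le \halb \, p_j \Tr \log (2\pi\eu \, \diag X^j) \; .
\]
Now apply (R1) and (\ref{eq:2}) and let $l \to \infty$.
\end{proof}

For real processes we use dithered quantization, cf.\ \cite{Z}. A {\it dither} is an i.i.d.\ uniform process $\rho$ in $[0,1)^V$ which is independent of the data at hand. Let $\hat\eta_v$ be the point of $\rho_v + \Z$ nearest to $\eta_v$. Then $\hat\eta - \eta$ is i.i.d.\ uniform on $[-\halb,\halb]$ and independent of these data. If $\eta \preceq C$, then $\hat\eta \preceq C + \frac{1}{12}$, and we obtain:

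\begin{cor}
\label{t8}
If $\eta \preceq C$, then $h(\hat\eta \mid \Omega , \rho) \le \halb\log\det \big( 2\pi\eu\,(C + \frac{1}{6}) \big)$.
\end{cor}

The rest of this section is needed only for the upper bound. We first select pivots.

\begin{lemma}
\label{t9}
Let $Q : \ell^2(J) \to \ell^2(R)$ be a random operator with $QQ^* = 1$ and $|R| > 0$, and let $0 < \theta < \halb$. There is a random set $S \subset J$ with $|S| = |R|$ such that the spectral projection of $Q1_SQ^*$ for $[0,\theta^2)$ has trace at most $8\theta|J|$.
\end{lemma}

\begin{proof}
For a random set $S \subset J$ put
\[
F_S = Q1_SQ^* + \theta^2 \; , \quad M = Q^*F_S^{-1}Q \; , \quad \Psi(S) = \log\det F_S - |S|\log\theta^{-1} \; .
\]
We have $0 \le M \le \theta^{-2}$ and $M_{SS} \le (1+\theta^2)^{-1}$. Adding to $S$ a set $T \subset J \setminus S$ changes $\log\det F_S$ by $\log\det(1 + M_{TT})$. Removing a set $T \subset S$ changes it by $\log\det(1 - M_{TT})$. Consider
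\[
J_+ = \{ v \in J \setminus S : 1 + M(v,v) > 2/\theta \} \; , \quad J_- = \{ v \in S : 1 - M(v,v) > 2\theta \} \; .
\]
By lemma \ref{t6}, adding a $p$-percolation of $J_+$, or removing one of $J_-$, increases $\Psi$ by at least $p|J_{\pm}|\log 2 - |J|(1+\theta^{-2})^2p^{3/2}$. Fix a small $p$ for which this is positive when $|J_{\pm}| = \theta^2|J|$. Since $\Psi$ is bounded, finitely many such steps lead from $\emptyset$ to a set $S$ for which both $|J_+|$ and $|J_-|$ are less than $\theta^2|J|$.

For this set we have $(1-2\theta)(|S| - \theta^2|J|) \le \Tr 1_SM \le |R|$. Hence $|S| \le |R| + 3\theta|J|$. Moreover $M(v,v) \le 2/\theta$ outside $J_+$, so that
\[
\Tr F_S^{-1} = \Tr M \le (2/\theta + 1)|J| \; .
\]
The spectral projection in question therefore has trace at most $2\theta^2\,\Tr F_S^{-1} \le 5\theta|J|$. Finally add or remove sites to make $|S| = |R|$. Adding sites does not increase this trace, and removing them increases it by at most the density removed.
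\end{proof}

\begin{prop}
\label{t10}
Let $G$ be an invertible random operator on $\ell^2(V)$ with $\|G^{\pm 1}\| \le K_0$. Let $m = 2^l$ with $l \ge 1$, and let $0 < \theta < \halb$. There are random partitions $R_1 , \ldots , R_m$ and $S_1 , \ldots , S_m$ of $V$ into sets of density $n/m$ and a random operator $G' = L\Theta U$ with these properties:\\
a) $L$ is block lower unipotent for $(R_j)$, $U$ is block upper unipotent for $(S_j)$, and $\Theta$ is a direct sum of invertible operators $\Theta_j : \ell^2(S_j) \to \ell^2(R_j)$.\\
b) $\rk(G' - G) \le 8nl\theta$.\\
c) $G' , L , \Theta , U$ and their inverses have norm at most $K_0^2(4/\theta)^{3l^2}$.\\
d) Every site belongs to each $R_j$ with probability $1/m$.
\end{prop}

\begin{proof}
We first halve a single block $T : \ell^2(J) \to \ell^2(I)$ with $\|T^{\pm 1}\| \le K$. Let $R$ be a $\halb$-percolation of $I$. Write $1_RT = PQ$ with $K^{-1} \le P \le K$ and $QQ^* = 1$. Choose $S$ by lemma \ref{t9} and write $Q = (Q_1 , Q_2)$ according to $J = S \cup (J \setminus S)$. Since $|S| = |R|$, we have $Q_1 = W|Q_1|$ with $W$ unitary. Put $Q_1' = W\max(|Q_1| , \theta)$ and
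\[
F = Q^*(Q_1' - Q_1 \, , \, 0) \; .
\]
Then $\|F\| \le \theta$ and $\rk F \le 8\theta|J|$. The operator $T' = T(1+F)$ satisfies $\|T'^{\pm 1}\| \le 2K$ and $1_RT' = P(Q_1' , Q_2)$. Hence
\[
T' = \begin{pmatrix} 1 & 0 \\ * & 1 \end{pmatrix}
\begin{pmatrix} PQ_1' & 0 \\ 0 & T'' \end{pmatrix}
\begin{pmatrix} 1 & Q_1'^{-1}Q_2 \\ 0 & 1 \end{pmatrix} \; , \qquad T'' = T'_{22} - T'_{21}Q_1'^{-1}Q_2 \; .
\]
The inverse of $T''$ is a corner of $T'^{-1}$. So the middle factor and its inverse have norm at most $4K/\theta$. The right factor and its inverse have norm at most $2/\theta$.

Now start with $G_0 = \Theta^{(0)} = G$ and $L_0 = U_0 = 1$. Given $G_i = L_i\Theta^{(i)}U_i$, halve every block of $\Theta^{(i)}$. This yields a block diagonal $F_i$ and a factorization $\Theta^{(i)}(1+F_i) = L'\Theta^{(i+1)}U'$. Put $L_{i+1} = L_iL'$ and $U_{i+1} = U'U_i$. Then
\[
G_{i+1} = L_{i+1}\Theta^{(i+1)}U_{i+1} = G_iU_i^{-1}(1+F_i)U_i \; , \qquad \rk(G_{i+1} - G_i) \le 8n\theta \; .
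\]
By induction $\|U_i^{\pm 1}\| \le (2/\theta)^i$, $\|(\Theta^{(i)})^{\pm 1}\| \le K_0(4/\theta)^i$ and $\|G_i^{\pm 1}\| \le K_0(2/\theta)^{i^2}$. Take $G' = G_l$. The bound for $L^{\pm 1}$ follows from $L = G'U^{-1}\Theta^{-1}$. Property d) holds because the rows were always split by fresh fair coins.
\end{proof}

\section{The dynamical systems}
\label{sec:4}

Let $\T = \R/\Z$ and let $A$ be the map $x \mapsto xf^*$ on $\R^V$ or $\T^V$. It commutes with $\Gamma$ and is given by an integer matrix with finitely many non-zero entries in each row and column. We have
\[
X_f = \{ x \in \T^V : Ax = 0 \} \; .
\]
On $\ell^2(V)$ the operator $|A|$ has spectral measure $\mu_f$, so that $\det A = \det_{\Nh\Gamma} f$ if $A$ is injective. Throughout, $z$ denotes a Haar distributed point of $\T^V$.

\begin{prop}
\label{t11}
For every action $Z$ we have
\[
h(X_f \times Z) \le h_{Z \times \T^V \times \Omega}(Z , z \mid Az , \Omega) \; .
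\]
\end{prop}

\begin{proof}
Let $x \in X_f$ and $z' \in \T^V$ be independent and Haar distributed. Then $z = x + z'$ is Haar distributed and $Az = Az'$. Hence a partition which determines $Z$ and $z$ given $Az$ and $\Omega$ pulls back to one which determines $Z$ and $x$ given $z'$ and $\Omega$. The process $z'$ may be absorbed into $\Omega$.
\end{proof}

Suppose that $A$ is injective on $\ell^2(V)$. Then so is $A^*$, and by duality $A$ maps $\T^V$ onto itself. Hence the representative $w \in [-\halb,\halb)^V$ of $Az$ is i.i.d.\ uniform. For $\varepsilon > 0$ set
\[
G_{\varepsilon} = A^*(AA^* + \varepsilon)^{-1} \; .
\]
As $\varepsilon \to 0$, both $AG_{\varepsilon}$ and $G_{\varepsilon}A$ tend strongly to $1$. Moreover $G_{\varepsilon}G_{\varepsilon}^* \le (A^*A + \varepsilon)^{-1}$.

The next result is not needed for theorem \ref{t1}, but it strengthens the conclusion of \cite{D} in another direction. Such statements were known for $\Z^d$ \cite{RS} and for special $f$ under orderability assumptions on $\Gamma$, \cite{H2}, \cite{LS}, \cite{LL}.

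\begin{prop}
\label{t12}
Assume that $\int \lambda^{-2}d\mu_f < \infty$, for example that $f$ is invertible over $L^1(\Gamma)$. Then the action $X_f \times \T^V$ is isomorphic to the Bernoulli shift $\T^V$. If $\Gamma$ is amenable and acts essentially freely on $X_f$, then $X_f$ is a Bernoulli shift of entropy $\log\det_{\Nh\Gamma} f$.
\end{prop}

\begin{proof}
By the assumption, $G_{\varepsilon}$ converges in the norm $\|\cdot\|_2$. So $s(w) = \lim G_{\varepsilon}w$ exists in $L^2$ at each site, and $As(w) = w$. The equivariant map $z \mapsto (z - s(w) , Az)$ takes values in $X_f \times \T^V$ and has inverse $(x , w) \mapsto x + s(w)$. It preserves measure because, given $Az$, the point $z$ is uniform on a coset of $X_f$. For amenable groups, free factors of Bernoulli shifts are Bernoulli by \cite{OW}. The entropy is given by \cite{LT} or by theorem \ref{t1}.
\end{proof}

\section{Proof of the lower bound}
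\label{sec:5}

In this section $\Gamma$ has property RBS. We begin with the determinant conjecture.

\medskip
\begin{proof} {\bf of theorem \ref{t3}}
Replacing $f$ by $f^*f$, we may assume that $f$ is square and $A \ge 0$. Let $P$ be the projection onto the kernel of $A$. Let $\xi$ be i.i.d.\ uniform on $\{-N , \ldots , N\}$ and independent of $\Omega$, so that $\xi \preceq N^2$. The integer valued process $A\xi$ determines $(1-P)\xi$. The quantization $\hat\eta$ of $\eta = 2P\xi$ gives $P\xi$ up to $\frac14$ at each site. Together they determine $\xi$. By RBS and (R4) we have $h(\xi \mid \Omega , \rho) = n\log(2N+1)$. Theorem \ref{t7} and corollary \ref{t8} now give
\[
n\log N \le \halb \int_{(0,\infty)} \log(N^2\lambda^2 + 1)\,d\mu_f + (\Tr P)\log N + C_0n
\]
with an absolute constant $C_0$. The interval $(0,\infty)$ has mass $n - \Tr P$, so the terms in $\log N$ cancel. Letting $N \to \infty$ we find $\int_{(0,\infty)} \log\lambda\,d\mu_f \ge -C_0n$. Apply this to $f^k$, divide by $k$ and let $k \to \infty$.
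\end{proof}

\begin{theorem}
\label{t13}
If $f$ is injective on $L^2(\Gamma)^n$, then for all $t \ge 0$ we have
\[
h(X_f \times B_t) \ge \log\ddet_{\Nh\Gamma} f + t \; .
\]
\end{theorem}

\begin{proof}
Denote the left hand side by $h_0$ and assume that it is finite. Fix $\sigma > 0$. Let $\xi$ be the i.i.d.\ process on $V$ obtained by rounding centered Gaussians of variance $\sigma^2$ to the nearest integer. Then $\xi \preceq (\sigma + \halb)^2$ and $H(\xi_v) \ge \halb\log(2\pi\eu\sigma^2)$. Let $\chi$ be the process $B_t$, labelled by integers. We work on the product of $\xi , \chi , z , \Omega$ and a dither $\rho$, and we set $\Kh = (z , \Omega , \rho)$. By RBS and (R4),
\begin{equation}
\label{eq:3}
h(\xi , \chi \mid \Kh) \ge \frac{n}{2}\log(2\pi\eu\sigma^2) + t \; .
\end{equation}
Put $y = G_{\varepsilon}\xi$ and $x = z + y - G_{\varepsilon}w \in \T^V$.

{\bf Claim} As $\varepsilon \to 0$, the law of $x$ converges weakly to the Haar measure of $X_f$.

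Translating $z$ by an element of $X_f$ does not change $w$. So the law of $x$ is invariant under translation by $X_f$. Moreover $Ax \equiv (AG_{\varepsilon} - 1)(\xi - w) \bmod \Z$, and the right hand side is negligible. Every limit law is therefore supported on $X_f$ and translation invariant. This proves the claim.

The process $x$ is independent of $\chi$ and $\Omega$. Hence the joint law of these three converges to the measure $\mu$ of $X_f \times B_t \times \Omega$, viewed on the compact space $\T^V \times B_t \times \Omega$. Fix $\beta > 0$. By (R3) there is a partition of $\mu$-entropy less than $h_0 + \beta$ which generates together with $\Omega$. The coordinates $x_{(e,i)}$ and $\chi_e$ can be approximated by functions of finitely many translates of a finite coarsening of this partition and of a finite partition of $\Omega$. We may perturb both partitions so that their atoms have $\mu$-null boundaries.

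We obtain a finite partition $\alpha$ with $H(\alpha) < h_0 + \beta$, and processes $\tilde x , \tilde\chi$ determined by $\alpha$ and $\Omega$, whose mean square distances from $x , \chi$ at each site are less than $\beta$. These strict inequalities hold for $\mu$. Since the boundaries are null, they also hold in our product space when $\varepsilon$ is small. Now let $\beta \to 0$ and $\varepsilon = \varepsilon(\beta) \to 0$.

Let $\nu \in [-\halb,\halb)^V$ represent $\tilde x - x$. It is negligible. So are the integer valued processes
\[
\Delta = [\,y + \nu - \hat y\,] \; , \quad \Delta' = [A(y+\nu)] - \xi = [(AG_{\varepsilon} - 1)\xi + A\nu] \; , \quad \Delta'' = \tilde\chi - \chi \; .
\]
For $\Delta$ this is lemma \ref{t4}\,b). For $\Delta'$ note that the rows of $A$ are finite and that $|[s]| \le 2|s|$.

Modulo $\Z$ we have $y + \nu \equiv \tilde x - z + G_{\varepsilon}w$, which is determined by $\alpha$ and $\Kh$. Adding $\hat y$ and $\Delta$ determines $y + \nu$ itself. Then $\Delta'$ gives $\xi$ and $\Delta''$ gives $\chi$. By (R1) and lemma \ref{t4}\,a),
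\[
h(\xi , \chi \mid \Kh) \le h_0 + h(\hat y \mid \Kh) + o(1) \; .
\]
For $\varepsilon \le 1$ we have $y \preceq (\sigma + \halb)^2(A^*A + \varepsilon)^{-1}$ and $\frac16 \le (\|A\|^2 + 1)(A^*A + \varepsilon)^{-1}$. Corollary \ref{t8} gives
\[
h(\hat y \mid \Kh) \le \frac{n}{2}\log \Big( 2\pi\eu \big( (\sigma + {\textstyle\halb})^2 + \|A\|^2 + 1 \big) \Big) - \log\det A \; .
\]
Compare with (\ref{eq:3}) and let $\sigma \to \infty$.
\end{proof}

\section{Proof of the upper bound}
\label{sec:6}

In this section $\Gamma$ is an arbitrary countably infinite group. By proposition \ref{t11}, theorem \ref{t2} is a consequence of the following relative version.

\begin{theorem}
\label{t14}
Assume that $\det_{\Nh\Gamma} f > 0$. Let $Z$ be an ergodic action with an invariant $\sigma$-algebra $\Fh$, and set $s = h_{Z \times \Omega}(Z \mid \Fh , \Omega)$. Then
\[
h_{Z \times \T^V \times \Omega}(Z , z \mid \Fh , Az , \Omega) \le \log\ddet_{\Nh\Gamma} f + \max\{ s , c(f) \} \; .
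\]
\end{theorem}

\begin{proof}
We may assume that $s < \infty$. All error terms refer to $m = 2^l \to \infty$, and they are uniform in the layer index $j$.

{\bf 1} We replace $A$ by an operator with a triangular factorization. The hypothesis implies that $A$ is injective, so $A = W|A|$ with $W$ unitary. Set
\[
\kappa = \exp(-\sqrt m) \; , \qquad G = \big( W\max(|A| , \kappa) \big)^{-1} \; .
\]
Apply proposition \ref{t10} with $\theta = 1/m$. Put $A' = G'^{-1}$, $D_j = \Theta_j^{-1}$ and $D = \Theta^{-1}$, so that
\begin{equation}
\label{eq:4}
UA'L = D \; .
\end{equation}
There is a number $K \ge \max(m , \|A\|)$ with $\log K = O(\sqrt m)$ which bounds all norms in part c) of the proposition. Both $G' - G$ and $A' - A$ have rank at most $\delta = 8nl/m + \mu_f([0,\kappa))$. Since $\log\lambda$ is $\mu_f$-integrable, we have $\mu_f([0,\kappa))\log\kappa^{-1} \to 0$. Therefore
\begin{equation}
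\label{eq:5}
\delta\log K \to 0 \; .
\end{equation}

{\bf Claim} The numbers $d_j = \log\det D_j$ satisfy
\begin{equation}
\label{eq:6}
\sum_{i \le m} d_i \le \log\det A + o(1) \qquad \mbox{and} \qquad -\sum_{i \le j} d_i \le c(f) + o(1) \; .
\end{equation}

The first sum is $\log\det A'$, and the first inequality follows from (\ref{eq:1}) and (\ref{eq:5}). For the second, put $R = R_{\le j}$, $S = S_{\le j}$ and $d = |R|$. The corner $1_RG'1_S$ is the product of the corresponding corners of $L , \Theta , U$. So its logarithmic determinant is $-\sum_{i \le j} d_i$. By (\ref{eq:1}) this is at most
\[
\delta\log K + \int_0^{(d-\delta)^+} \log\mu_t(1_RG1_S)\,dt \; .
\]
The integral is at most $\Tr\log^+|G| \le \int_{[0,1)} \log\lambda^{-1}d\mu_f$. Now suppose that $\int\lambda^{-2}d\mu_f \le n$. Since $G$ does not depend on $\Omega$, part d) of the proposition gives
\[
\int_0^d \mu_t(1_RG1_S)^2\,dt \le \Tr 1_RGG^* = \frac{d}{n}\,\Tr GG^* \le d \; .
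\]
Using $\log x \le (x^2 - 1)/2$, the integral is then at most $\delta/2$. This proves the claim.

{\bf 2} Next we choose the integers which will be used to lift $z$. Put
\[
\sigma = K^2 \; , \qquad a = \frac{n}{2m}\log(2\pi\eu\sigma^2) = O(m^{-1/2}) \; .
\]
For $b \ge 1$ let $\Sigma$ be the set of points of $\Z^b$ of Euclidean norm at most $\sigma\sqrt b$. Set $M = |\Sigma|$ and $p = n/(mb)$, and fix a bijection of $\Sigma$ with $\Z/M$. The unit cubes around the points of $\Sigma$ cover the ball of radius $(\sigma - \halb)\sqrt b$. Hence $\liminf_b b^{-1}\log M \ge \halb\log(2\pi\eu(\sigma - \halb)^2)$. We can therefore fix $b$ so large that
\begin{equation}
\label{eq:7}
p < 1 \; , \qquad p\log M \ge a - O(m^{-2}) \; , \qquad H_2(p) \le m^{-2} \; .
\end{equation}
By symmetry, the coordinates of a uniform point of $\Sigma$ are centered and uncorrelated, with variance at most $\sigma^2$.

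Cut each $R_j$ into $b$ random sets of density $p$ and choose random bijections between them. This divides $R_j$ into ordered classes of $b$ sites. Let $T_j$ be the set of first sites of these classes.

Adjoin to $Z \times \T^V \times \Omega$ an i.i.d.\ uniform process $r \in (\Z/M)^V$ and two dithers $\rho , \rho'$. Put $\Kh = (\Omega , r , \rho , \rho')$. Since these can be absorbed into $\Omega$, it suffices to bound $h(Z , z \mid \Fh , Az , \Kh)$. Let $Y_j$ be the factor generated by $Z$, $\Omega$ and the restrictions $z|_{R_{\le j}}$, $r|_{R_{\le j}}$, $\rho|_{S_{\le j}}$. It is ergodic, because $Z$ is ergodic and Bernoulli shifts are weakly mixing.

{\bf 3} We construct inductively a real process $u_j$ on $R_j$ and a partition $q_j$, both defined on $Y_j$. The idea is that the integer part of $u_j$ carries part of $q_{j-1}$. By (R3) we can choose $q_0$ with $H(q_0) \le s + 1/m$ such that $q_0 , \Fh , \Omega$ determine $Z$.

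Given $q_{j-1}$, apply lemma \ref{t5} on $Y_{j-1}$ with the set $T_j$. We get a process $q_{j-1}^*$ on $T_j$ and a partition $\beta_j$. Define an integer valued process $k_j$ on $R_j$ by letting its restriction to the class of $v \in T_j$ be the point of $\Sigma$ corresponding to
\[
q_{j-1}^*(v) + r(v) \in \Z/M \; .
\]
Let $\tau_j \in [-\halb,\halb)^{R_j}$ be the representative of $z|_{R_j} - \sum_{i<j} L_{ji}u_i$ modulo $\Z$, and set
\[
u_j = k_j + \tau_j \; , \qquad \eta_j = D_ju_j \; .
\]
Given $Y_{j-1}$, the restrictions of $k_j$ to the classes and the coordinates of $\tau_j$ are all independent and uniformly distributed. So $u_j$ is centered given $Y_{j-1}$, and $u_j \preceq \sigma^2 + \frac{1}{12}$.

Quantize $\eta_j$ with the dither $\rho|_{S_j}$. Since $1 \le K^2D_jD_j^*$, corollary \ref{t8} gives
\[
h_{Y_j}(\hat\eta_j \mid \Omega , \rho|_{S_j}) \le \halb\log\det \big( 2\pi\eu\,(\sigma^2 + K^2)D_jD_j^* \big) \le a + d_j + O(m^{-2}) \; .
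\]
By (R2) there is a partition $\alpha_j$ of $Y_j$ with $H(\alpha_j) \le a + d_j + O(m^{-2})$ which together with $\Kh$ determines $\hat\eta_j$. Set $q_j = (\alpha_j , \beta_j)$. Lemma \ref{t5} and (\ref{eq:7}) show that
\[
H(q_j) \le \max\{ H(q_{j-1}) , a \} + d_j + O(m^{-2}) \; .
\]
Thus the numbers $t_j = H(q_j) - \sum_{i \le j} d_i$ satisfy
\[
t_j \le \max \Big\{ t_{j-1} \, , \, a - \sum_{i<j} d_i \Big\} + O(m^{-2}) \; .
\]
With (\ref{eq:6}) and $a \to 0$ we conclude that
\begin{equation}
\label{eq:8}
H(q_m) \le \log\det A + \max\{ s , c(f) \} + o(1) \; .
\end{equation}

{\bf 4} We now correct for the difference between $A$ and $A'$. Let $u , k , \tau , \eta , \hat\eta$ be the processes on $V$ with the components above. Then $u \preceq \sigma^2 + \frac{1}{12}$ and $\eta = Du$. Set
\[
y = Lu \; , \qquad \xi = Ay \; .
\]
The definition of $\tau_j$ gives $y \equiv z$, and hence $\xi \equiv Az$ modulo $\Z$.

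Choose a random set $T_0$ with $|T_0| \le \delta$ and a random isometry $W_0$ of $\ell^2(T_0)$ onto the closed range of $A - A'$. Put $\zeta = K^3W_0^*(A - A')y$ and quantize it with the dither $\rho'$. We have $\zeta \preceq K^{O(1)}$ on $T_0$. So corollary \ref{t8} and (\ref{eq:5}) give
\begin{equation}
\label{eq:9}
h(\hat\zeta \mid \Kh) = O(\delta\log K) = o(1) \; .
\end{equation}
Set
\[
\xi' = \xi - K^{-3}W_0\hat\zeta \; , \qquad \eta' = U\xi' \; , \qquad \nu = K^{-3}W_0(\zeta - \hat\zeta) \; .
\]
Then $\xi' = A'y + \nu$ and $\nu \preceq K^{-6}$. By (\ref{eq:4}) we have $\eta' = \eta + U\nu$, and both $U\nu$ and $D^{-1}U\nu$ are negligible. Lemma \ref{t4} shows that the integer valued processes
\[
\Delta = [\eta' - \hat\eta] = [(\eta - \hat\eta) + U\nu] \; , \qquad \Delta' = [D^{-1}\eta'] - k = [\tau + D^{-1}U\nu]
\]
are negligible and that
\begin{equation}
\label{eq:10}
h(\Delta , \Delta' \mid \Kh) = o(1) \; .
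\end{equation}

{\bf Claim} The data $q_m , \hat\zeta , \Delta , \Delta' , Az$ and $\Kh$ determine $\xi$ and $q_0$.

They determine $\xi - \xi'$, and hence $\xi' \bmod \Z$. Suppose that $q_j$ and $\xi'|_{S_i}$ for all $i > j$ are determined. This is true for $j = m$. Since $U$ is block upper unipotent,
\[
\eta'|_{S_j} = \xi'|_{S_j} + \sum_{i>j} U_{ji}\,\xi'|_{S_i}
\]
is determined modulo $\Z$. The partition $\alpha_j$ gives $\hat\eta_j$. So on $S_j$ we know the class of $\eta' - \hat\eta$ modulo $\Z$ and also its nearest integer $\Delta$. This determines $\eta'|_{S_j}$ and hence $\xi'|_{S_j}$. Next we obtain
\[
k_j = [D_j^{-1}\eta'|_{S_j}] - \Delta'|_{R_j} \; .
\]
From $k_j$ and $r$ we recover $q_{j-1}^*$. Together with $\beta_j$ this gives $q_{j-1}$. The claim follows by descending induction.

Finally $y = \lim_{\varepsilon \to 0} G_{\varepsilon}\xi$ in $L^2$ at each site, so $\xi$ determines $y$ and therefore $z$. Also $q_0 , \Fh , \Omega$ determine $Z$. By (R1), (\ref{eq:9}) and (\ref{eq:10}) we get
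\[
h(Z , z \mid \Fh , Az , \Kh) \le H(q_m) + o(1) \; .
\]
The left hand side does not depend on $m$, and the theorem follows from (\ref{eq:8}).
\end{proof}

\begin{proof} {\bf of theorem \ref{t1}}
Theorem \ref{t3} gives $\det_{\Nh\Gamma} f \ge 1$. Part a) follows from theorem \ref{t13} and from theorem \ref{t2} with $Z = B_t$. Part b) is the case $t = c(f) = 0$.

For c), note that $X_f^k$ belongs to the block diagonal matrix with $k$ copies of $f$. Theorem \ref{t13} gives the lower bound. Let $z_1 , z_2 , \ldots$ be independent Haar points of $\T^V$ and put
\[
s_k = h(z_1 , \ldots , z_k \mid Az_1 , \ldots , Az_k , \Omega) \; , \qquad s_0 = 0 \; .
\]
Proposition \ref{t11} gives $h(X_f^k) \le s_k$. Theorem \ref{t14} gives $s_k \le \log\det A + \max\{ s_{k-1} , c(f) \}$. Since $\log\det A \ge 0$, induction yields $s_k \le k\log\det A + c(f)$.
\end{proof}

\section{Further remarks}
\label{sec:7}

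We first give an example. Let $\Gamma$ be free on two generators $g_1 , g_2$ and let $f = 4 - g_1 - g_1^{-1} - g_2 - g_2^{-1}$. Then $f^{-1} = \frac38\sum_{\gamma} 3^{-|\gamma|}\gamma$, where $|\gamma|$ is the word length, and $\|f^{-1}\|_2^2 = 15/64$. By proposition \ref{t12} the non-trivial action $X_f$ is mixing. It is therefore free, since $\Gamma$ is torsion free. The number $\log\det_{\Nh\Gamma} f$ is the tree entropy of the $4$-regular tree, which is $\log(27/8)$, see \cite{Ly}. So by theorem \ref{t1}\,b), the infimum of the Shannon entropies of the generating partitions of this harmonic model is exactly $\log(27/8)$.

The statement one would like to have is that $h_f = \log\det_{\Nh\Gamma} f$ for every injective $f$ over a group with property RBS. We have neither proved nor disproved it. The constant $c(f)$ enters only through the second inequality in (\ref{eq:6}). If the first layers have small pivots, their lifts have room for more entropy than has been produced so far. The unused room is lost unless a second factor $Z$ is available to fill it.

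By theorem \ref{t1}, the full statement for a given $f$ is equivalent to either of the equations
\[
h(X_f \times B_t) = h_f + t \quad \mbox{for one} \; t \ge c(f) \; , \qquad h(X_f^k) = k\,h_f \quad \mbox{for all} \; k \; .
\]
Both are special cases of the additivity of Rokhlin entropy under direct products, a problem raised in \cite{S3}. A counterexample with $\Gamma$ sofic and $X_f$ free would thus disprove additivity. By \cite{H1} it would also show that Rokhlin entropy can exceed a finite sofic entropy.

\end{document}
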